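\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\bU}{\mathbb U}
\newcommand{\bW}{\mathbb W}
\newcommand{\bX}{\mathbb X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
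\newcommand{\fq}{\mathfrak q}
\newcommand{\st}{\mathsf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[The multi-phase Mullins--Sekerka flow]{Analysis of the multi-phase
Mullins--Sekerka flow with triple junctions and quadruple points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Phase separation in multi-component systems is described by the multi-phase
Mullins--Sekerka flow, introduced by Bronsard, Garcke and Stoth in 1998. We show
that this flow has a unique strong local-in-time solution in the presence of
junctions. The result covers planar networks and three-dimensional clusters with
triple lines and quadruple points, with general surface tensions, and it also
holds for the multi-phase Hele-Shaw flow. Solutions starting near a local
minimizer of the energy exist globally and converge. The proof uses maximal
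regularity in time-weighted $L_p$-spaces over the Hilbert scale given by the
gradient flow structure.
\end{abstract}

\maketitle

\section{Introduction}

The Mullins--Sekerka flow is the basic sharp interface model for phase separation
by bulk diffusion. For two phases, classical solutions were constructed by Chen,
Hong and Yi \cite{CHY} and by Escher and Simonett \cite{ES}; see \cite{HS,FHLS}
for weak solutions and weak-strong uniqueness. With three or more phases the
interfaces meet at triple junctions, and in space the triple lines meet at
quadruple points. Bronsard, Garcke and Stoth \cite{BGS} obtained the corresponding
model as the formal limit of a Cahn--Hilliard system. They constructed weak
solutions under the hypothesis that their time discretization loses no area in the
limit. A finite element method is given in \cite{EGN}. To our knowledge, existence
and uniqueness of strong solutions with junctions have remained open, even for
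three phases in the plane with equal surface tensions. We settle this problem in
dimensions two and three.

Let $\Omega$ be divided into phases $\Omega_1,\dots,\Omega_N$ with characteristic
functions $\chi_i$. We denote the interfaces by $\Gamma_{ij}$ and their union by
$\Gamma$. The energy is
\begin{equation}\label{eq:energy}
\cE=\sum_{i<j}\sigma_{ij}\,\mathcal H^{d-1}(\Gamma_{ij}).
\end{equation}
On $\Gamma_{ij}$ let $\nu$ be the unit normal pointing into $\Omega_j$, let
$H=-\operatorname{div}_\Gamma\nu$ be the mean curvature, and let $V$ be the normal
velocity. The chemical potentials $w_1,\dots,w_N$ are defined in all of $\Omega$
and satisfy
\begin{equation}\label{eq:MS}
\Delta w_k=0\ \text{ in }\Omega\setminus\Gamma,\qquad
m_k[\![\nabla w_k]\!]\cdot\nu=-V[\![\chi_k]\!]\ \text{ on }\Gamma,
\end{equation}
with no flux through $\partial\Omega$. Here $[\![\cdot]\!]$ is the jump in the
direction of $\nu$. The system is closed by the Gibbs--Thomson law and Young's
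law,
\begin{align}
w_i-w_j&=-\sigma_{ij}H&&\text{on }\Gamma_{ij},\label{eq:GT}\\
\sigma_{ij}\eta_{ij}+\sigma_{jk}\eta_{jk}+\sigma_{ki}\eta_{ki}&=0
&&\text{where }\Gamma_{ij},\Gamma_{jk},\Gamma_{ki}\text{ meet},\label{eq:Young}
\end{align}
in which $\eta_{ij}$ is the outer conormal of $\Gamma_{ij}$. For $m_k=1$ this is
the system of \cite{BGS,EGN}. We treat at the same time the multi-phase Hele-Shaw
(or Muskat) flow with surface tension. There $w_i$ is a pressure, defined in
$\Omega_i$ only, and \eqref{eq:MS} is replaced by
\begin{equation}\label{eq:HS}
\Delta w_i=0\ \text{ in }\Omega_i,\qquad
V=-m_i\partial_\nu w_i=-m_j\partial_\nu w_j\ \text{ on }\Gamma_{ij}.
\end{equation}
Our standing assumptions are as follows.
\begin{itemize}
\item[(G)] We have $d\in\{2,3\}$, and $\Omega$ is a bounded Lipschitz domain in
$\R^d$ or a flat torus. The interfaces stay away from $\partial\Omega$. They meet
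only at triple junctions and, if $d=3$, at quadruple points.
\item[(P)] The constants $m_i$ and $\sigma_{ij}=\sigma_{ji}$ are positive, and
$\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ whenever the phases $i,j,k$ meet.
\end{itemize}

Theorem \ref{thm:LWP} gives existence, geometric uniqueness, continuous dependence
and analyticity in time for both flows. It applies to every initial cluster which
satisfies Young's law and has interfaces of class $H^{2+\delta}$ for some
$\delta>0$. Theorem \ref{thm:stab} gives global existence and convergence near
local minimizers of $\cE$, such as standard double and triple bubbles.

The closest earlier results concern a single interface meeting a fixed wall.
Abels, Rauchecker and Wilke \cite{ARW} treat the Mullins--Sekerka flow with a
ninety degree angle, where reflection is available. One-phase Darcy flow with a
contact angle is studied in \cite{KM,BCG}, and the multi-phase Muskat problem with
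disjoint interfaces in \cite{BM}. For local laws of motion with triple junctions
we refer to \cite{BR,DGK,GG}. In our problem the law is nonlocal, and it involves
harmonic functions in regions with moving edges and corners.

We adopt the time-weighted $L_p$-setting in which Garcke and Wilke \cite{GW} solve a
Cahn--Hilliard--Canham--Helfrich system, building on \cite{KPW,LPW}. They pass to
a fixed reference surface and invert the coupled linear system by substitution.
They then choose the exponent and the weight in time, separately from the exponent
in space, so that the trace space controls all coefficients. As they point out,
the exponent in space may be $2$. Here we solve the parabolic
problem in the Hilbert spaces given by energy and dissipation. In this way we need
no regularity of the potentials beyond $H^1$, and their edge and corner
singularities never have to be analysed. A nonlocal tangential correction of the
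height function goes back to Depner, Garcke and Kohsaka \cite{DGK}. The use of a
shifted mean curvature as coordinate is taken from Shatah and Zeng \cite{SZ}.

Section \ref{sec:model} defines clusters and strong solutions and derives the
energy identity. In Section \ref{sec:GS} we describe all clusters near a reference
cluster by a scalar height function. Section \ref{sec:FA} introduces the function
spaces and eliminates Young's law, which is a nonlinear boundary condition. Local
well-posedness is proved in Section \ref{sec:LWP}, and stability in Section
\ref{sec:stab}.

\section{The governing equations}\label{sec:model}

Consider the set of all $x\in[0,\infty)^{d+1}$ with at least two vanishing
coordinates. It consists of three half-lines if $d=2$ and of six quadrants if
$d=3$, which we call sheets. Let $\Sigma$ be a compact space with a finite atlas
of charts onto relatively open subsets of this set, the transition maps being
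smooth on each closed sheet. Then $\Sigma$ consists of finitely many closed
\emph{faces}, \emph{edges} and \emph{vertices}, corresponding to two, three and
four vanishing coordinates. We write the proofs for $d=3$. If $d=2$, the edges are
points, and everything that concerns vertices or tangents of edges is to be
omitted.

Spaces such as $H^s(\Sigma)$, $W^k_q(\Sigma)$ and $C^1(\Sigma)$ are products of
the usual spaces over the faces, with no condition on the edges. For $q>2$ we set
\[
\bX=\{X\in W^2_q(\Sigma;\R^d)\mid X\text{ is continuous on }\Sigma\},
\]
with the obvious change if $\Omega$ is a torus. A \emph{cluster} is a bi-Lipschitz
map $X\in\bX$ onto a set $\Gamma\subset\Omega$, together with a partition of
$\Omega\setminus\Gamma$ into nonempty open Lipschitz sets
$\Omega_1,\dots,\Omega_N$. We require that exactly two, three and four phases are
present at inner points of faces, inner points of edges and vertices,
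respectively, and that each pair of these is separated by exactly one sheet.

To each face $F$ we assign the ordered pair $(i,j)$ of its adjacent phases. These
labels are kept fixed when clusters are compared. On $F$ we write
$\sigma=\sigma_{ij}$ and $[y]=y_i-y_j$ for $y\in\R^N$. For a function $h$ on
$\Sigma$ we put $h_{ij}=-h_{ji}=h|_F$. On an edge $e$ with phases $i<j<k$ we
define
\[
\fd_eh=h_{ij}+h_{jk}+h_{ki},
\]
and we call $h$ \emph{compatible} if $\fd h:=(\fd_eh)_e=0$. At a vertex, every $h$
which is continuous on the faces satisfies
\begin{equation}\label{eq:dd}
\textstyle\sum_e\pm\,\fd_eh=0,
\end{equation}
with alternating signs for the four edges.

The vector in \eqref{eq:Young} arises from $\fd(\sigma\nu)$ by a rotation through
a right angle about the edge. Hence Young's law reads $\fd(\sigma\nu)=0$, and we
call such clusters \emph{balanced}. At a point of a balanced cluster we can write
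$\sigma\nu=\xi_i-\xi_j$, with one vector $\xi_i$ for each phase present. These
vectors are affinely independent. On an edge this follows from (P). At a vertex,
all four edges would otherwise be parallel, which is impossible since the corner
angles of the faces lie in $(0,\pi)$.

The edges at a vertex are perpendicular to the facets of the tetrahedron with
corners $\xi_i$, whose sides have lengths $\sigma_{ij}$. So the corner angles are
constant along continuous families of balanced clusters. Let $\theta<\pi$ be the
largest of them, and put $\theta=\pi/2$ if there are no vertices. We assume
throughout that
\begin{equation}\label{eq:q}
0<1-\frac2q<\delta<\frac12\qquad\text{and}\qquad 2-\frac2q<\frac\pi\theta .
\end{equation}
For given $\delta\in(0,1/2)$ this holds for all $q>2$ close to $2$.

Let $D_i=\Omega$ in the case of \eqref{eq:MS} and $D_i=\Omega_i$ in the case of
\eqref{eq:HS}, and let $\cP=\prod_iH^1(D_i)$. Both laws have the weak form
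\begin{equation}\label{eq:weak}
\int_\Gamma V[\varphi]\,d\mathcal H^{d-1}
+\sum_im_i\int_{D_i}\nabla w_i\cdot\nabla\varphi_i\,dx=0
\qquad\text{for all }\varphi\in\cP .
\end{equation}

\begin{defi}\label{def:sol}
A family of partitions $(\Omega_i(t))_i$, $0\le t<T$, is a \emph{strong solution}
if the following holds.
\begin{enumerate}
\item[(i)] Each time has a relatively open neighbourhood $J\subset[0,T)$ on which
the partitions are given by balanced clusters $X(t)$ with
\[
X\in C(J;\bX)\cap C^{1+\beta}_{\rm loc}(J\setminus\{0\};W^1_q(\Sigma)),\qquad
\sup_J\|H\circ X\|_{H^s(\Sigma)}<\infty,
\]
for some $\beta>0$ and $s>1-2/q$.
\item[(ii)] For each $t>0$ there is $w\in\cP$ satisfying \eqref{eq:GT} and
\eqref{eq:weak}, where $V\circ X=\partial_tX\cdot\nu$.
\end{enumerate}
\end{defi}

Thus uniqueness will mean uniqueness of the evolving phases, regardless of their
parametrization. If $Y\in H^1(\Sigma;\R^d)$ has matching traces on the edges, then
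\begin{equation}\label{eq:var}
\cE'(X)Y=-\int_\Gamma\sigma H\,\nu\cdot Y\,d\mathcal H^{d-1}
+\sum_e\int_{X(e)}\sum_{F\supset e}\sigma_F\eta_F\cdot Y\,d\mathcal H^{d-2}.
\end{equation}
We take $Y=\partial_tX$ here and $\varphi=w$ in \eqref{eq:weak}, and find that
strong solutions satisfy
\begin{equation}\label{eq:decay}
\frac d{dt}\cE=-\sum_im_i\int_{D_i}|\nabla w_i|^2\,dx,\qquad t>0 .
\end{equation}
Locally constant test functions show that the volume of every phase is conserved.
For \eqref{eq:HS} the same is true of every component of a phase.

\section{Geometric setting}\label{sec:GS}

We fix a balanced cluster $X_*$ with image $\Gamma_*$ and normal $\nu_*$. Since
the junctions move, a normal displacement has to be accompanied by a tangential
one. Velocities will lie in Sobolev spaces of negative order, so we construct this
correction without taking traces.

\begin{lemma}\label{lem:R}
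There is a linear operator $R$ from scalar to $\R^N$-valued functions on $\Sigma$
with $[Rh]=h$, which is bounded in $H^s$ for $|s|\le1$, in $W^k_r$ for $k\le2$ and
$1<r<\infty$, and in $C^0$ and $C^1$. If $h\in H^s(\Sigma)$, $s>1/2$, is
compatible, then $Rh$ has matching traces. For $h\in C^0(\Sigma)$ the jumps of
$Rh$ across the edges are bounded by $C\|\fd h\|_\infty$.
\end{lemma}

\begin{proof}
It suffices to find a bounded operator $\tilde R$ such that, on the edges,
$\tilde Rh$ has matching traces and $[\tilde Rh]=h$, both up to linear
combinations of values of $\fd h$. Indeed, on a face with label $(i,j)$ we can
then put $Rh=\tilde Rh+\frac12(h-[\tilde Rh])(\mathbf e_i-\mathbf e_j)$. By a
partition of unity, $\tilde R$ may be constructed locally. Away from the edges we
take $\tilde R=0$. Near an inner point of an edge $e$ we identify the three sheets
by the chart and regard $h$ as an $\R^3$-valued function. There we put
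$\tilde Rh=Q_eh$, where $Q_e$ is a matrix with $[Q_ec]_F=c_F$ for $F\supset e$
whenever $\fd_ec=0$.

Now consider a vertex. We choose $Q:\R^6\to\R^N$ with $[Qc]=c$ for all
$c\in\bigcap_e\ker\fd_e$. By extending $Q$ from this subspace, first to
$\ker\fd_e$ and then to $\R^6$, we obtain matrices $Q_e$ with the property above.
They have the form $Q_e=Q+\sum_fc_{ef}\fd_f$, where $c_{ef}\in\R^N$ and $f$ runs
over the four edges.

For each quadrant $F$ and each edge $e$, let $a_{F,e}$ be the unit vector of one
of the two axes of $F$, namely that of $e$ if $e\subset F$. Put
$h^e(r)=(h_F(ra_{F,e}))_F\in\R^6$. With $y=(1,2)$ and $y'=(2,1)$ define
\[
I^{e,e'}h(x_1,x_2)=\big(h_F(x_1a_{F,e}+x_2y)+h_F(x_1y'+x_2a_{F,e'})
-h_F(x_1y'+x_2y)\big)_F .
\]
Each term is a composition with an invertible linear map sending the quadrant into
itself, so it is bounded in all the spaces listed. The traces of $I^{e,e'}h$ on
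the two axes are $h^e$ and $h^{e'}$. On the quadrant with axes $e$ and $e'$ we set
\[
\tilde Rh=QI^{e,e'}h+\sum_f\big(c_{ef}\,\fd_fI^{e,f}h+c_{e'f}\,\fd_fI^{f,e'}h\big).
\]
Its trace on $e$ is $Q_eh^e+\sum_fc_{e'f}\fd_fh^f$, and similarly on $e'$. Since
$\fd_fh^f=\fd_fh$, the lemma follows.
\end{proof}

Continuous functions which are smooth on the faces are dense among the elements of
$W^1_q(\Sigma)$, and of $H^1(\Sigma)$, with matching traces. To see this, one
first approximates by functions which are constant near the vertices. Along an
edge one then approximates the function on one sheet and its differences to the
other two, which have zero trace.

By Young's law, $(\xi_i)_i=R(\sigma\nu_*)$ is continuous and of class $W^1_q$.
Near any point, the $\xi_i$ of the phases present there are affinely independent.
Hence $Y\mapsto(\xi_i\cdot Y)_i$, with $i$ running over these phases, is onto
modulo constant vectors. Local right inverses and a partition of unity give a
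continuous field $P_*\in W^1_q(\Sigma;\R^{d\times N})$ with
$\sigma\nu_*\cdot P_*y=[y]$ for all $y\in\R^N$. We choose a continuous, facewise
smooth $P$ with $\|P-P_*\|_{W^1_q}\le\eps$ and define
\[
Z_0h=PRh,\qquad B_*h=\sigma\nu_*\cdot Z_0h=h+\sigma\nu_*\cdot(P-P_*)Rh .
\]
The number $\eps>0$ is small, depending only on $X_*$. In expressions such as
$C\eps$ the constant does not depend on $\eps$. Let
\[
\bW=\{h\in W^2_q(\Sigma)\mid\fd h=0\},\qquad \cV=\{h\in H^1(\Sigma)\mid\fd h=0\}.
\]
Then $Z_0\bW\subset\bX$ and $B_*\cV\subset\cV$. Functions in $W^1_q$ are
multipliers of $H^s$ for $|s|\le1$. Therefore $\|B_*-I\|\le C\eps$ in $H^{\pm1}$,
$\cV$, $L_q$ and $L_{q'}$. So $B_*$ is invertible in these spaces, and by
interpolation in $H^s$ for $|s|\le1$. We put
\[
Z=Z_0B_*^{-1},\qquad\text{so that}\qquad\sigma\nu_*\cdot Zz=z .
\]

\begin{proposition}\label{pro:graph}
For each $\tilde X\in\bX$ close to $X_*$ there are $h\in\bW$ and a homeomorphism
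$\psi$ of $\Sigma$, which is a $C^1$-diffeomorphism of each face, with
$\tilde X\circ\psi=X_*+Z_0h$. As $\tilde X\to X_*$, we have $h\to0$ in $\bW$ and
$\psi\to{\rm id}$ in $C^1$. Moreover,
\begin{equation}\label{eq:graphLip}
\|h_1-h_2\|_{W^1_q}+\|\psi_1-\psi_2\|_\infty\le C\|\tilde X_1-\tilde X_2\|_{W^1_q}.
\end{equation}
\end{proposition}

\begin{proof}
We extend maps on a face $F$ to a slightly larger surface by a fixed linear
extension operator. Let $\mathsf n$ be a smooth field uniformly close to
$\nu_*/\sigma$. Then $\Psi(x,s)=\tilde X(x)+s\mathsf n(x)$ is a
$C^1$-diffeomorphism on a neighbourhood of $F\times\{0\}$ which does not depend on
$\tilde X$. For small $h\in C^0(\Sigma)$, compatible or not, we define $(\psi,s)$
on $F$ by
\[
\Psi(\psi,s)=Y:=X_*+Z_0h .
\]
Let $\varpi$ be the gradient of the last component of $\Psi^{-1}$, evaluated at
$Y$. We may assume $|\varpi-\sigma\nu_*|\le\eps$. Then $h\mapsto h-s$ has
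derivative $I-\varpi\cdot Z_0$ and is a contraction in the supremum norm. At $h=0$
we have $\|s\|_\infty\le C\|\tilde X-X_*\|_\infty$. For $h\in W^2_q$,
\[
D^2s=\varpi\cdot\big(D^2Y-D^2\Psi(\psi,s)[D(\psi,s),D(\psi,s)]\big).
\]
As $\tilde X\to X_*$ in $\bX$ and $h\to0$ in $C^1$, we have
$(\psi,s)\to({\rm id},0)$ in $C^1$, and the second term in the bracket tends to
$D^2X_*$ in $L_q$. Hence
\[
\|D^2(h-s)\|_{L_q}\le C\eps\|D^2h\|_{L_q}+o(1).
\]
Fix $\eps_2>0$. The set $\{\|h\|_\infty\le\eps_0,\ \|D^2h\|_{L_q}\le\eps_2\}$ is
closed in $C^0$, and it is small in $C^1$ if $\eps_0$ is small. It is therefore
invariant if $\eps_0$, and then $\|\tilde X-X_*\|_\bX$, are small enough. We
obtain a fixed point $h$. It satisfies $s=0$ and tends to $0$ in $W^2_q$ as
$\tilde X\to X_*$.

Next we show that $b:=\|\fd h\|_\infty$ vanishes. For $x$ on an edge, the points
$Y_F(x)$, $F\ni x$, lie on the extended faces of $\tilde X$. By Lemma \ref{lem:R}
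they are within $Cb$ of each other. If $x$ is a vertex, the normals span $\R^3$,
so these points are within $Cb$ of $\tilde X(x)$.

For general $x\in e$, fix $F\supset e$ and let $y\in\tilde X(e)$ be closest to
$Y_F(x)$. The components of $Y_F(x)-y$ along the three normals are at most
$Cb+o(1)|Y_F(x)-y|$. The component along the edge vanishes unless
$y=\tilde X(x_0)$ for a vertex $x_0$. In that case the inward tangent $\st$ at $y$
satisfies
\[
0\ge\st\cdot(Y_F(x)-y)\ge\st\cdot(Y_F(x_0)-y)\ge-Cb .
\]
Thus $|Y_F(x)-y|\le Cb$ for all three faces. Using $\fd(\sigma\nu_*)=0$ we get
\[
|\fd_e(B_*h)(x)|=\Big|\sum_{F\supset e}\pm\sigma_F\nu_{*F}(x)\cdot(Y_F(x)-y)\Big|
\le o(1)\,b,\qquad |\fd(B_*h-h)|\le C\eps b .
\]
Hence $b=0$. The same estimates now show that $\psi$ fixes the vertices and maps
each edge into itself. Being $C^1$-close to the identity, it maps each edge, and
then each face, diffeomorphically onto itself.

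The contraction depends Lipschitz continuously on $\tilde X\in C^0$, which bounds
$\|h_1-h_2\|_\infty$ and $\|\psi_1-\psi_2\|_\infty$. Finally,
$(\tilde\nu\circ\psi)\cdot DY=0$ gives
\[
(\tilde\nu_1\circ\psi_1)\cdot DZ_0(h_1-h_2)
=(\tilde\nu_2\circ\psi_2-\tilde\nu_1\circ\psi_1)\cdot DY_2 .
\]
As $\tilde\nu_1$ is bounded in $W^1_q$, the $L_q$-norm of the right side is at
most $C\|\tilde X_1-\tilde X_2\|_{W^1_q}+C\|\psi_1-\psi_2\|_\infty$. The left side
differs from $\sigma^{-1}D(h_1-h_2)$ by at most
$C\eps\|h_1-h_2\|_{W^1_q}+C_\eps\|h_1-h_2\|_\infty$ in $L_q$. This proves
\eqref{eq:graphLip}.
\end{proof}

\section{Functional analytic setting}\label{sec:FA}

\subsection{Function spaces}

We give $\Sigma$ the metric induced by $X_*$, with area element $dS$, and regard
surface gradients as vectors in $\R^d$. Dual spaces and adjoints refer to the
inner product $(f,g)=\int_\Sigma\sigma^{-1}fg\,dS$. In particular
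$H^r(\Sigma)'=H^{-r}(\Sigma)$ for $|r|<1/2$. From now on $\cP$ is the space of
potentials for $X_*$. We put
\[
\gamma w=[w]\circ X_*,\qquad\cY=\gamma\cP,
\]
with the quotient norm. Since the phases are Lipschitz sets,
$\cY=\gamma H^1(\Omega;\R^N)$ for both flows.

\begin{lemma}\label{lem:scale}
We have $H^1_0(\Sigma)\hookrightarrow\cY\hookrightarrow H^{1/2}(\Sigma)$, and
$[\cV',\cY]_{2(1+r)/3}=H^r(\Sigma)$ for $0<r<1/2$.
\end{lemma}

\begin{proof}
Let $0<r<r'<1/2$. From $H^1_0\subset\cV\subset H^1$ we get $[L_2,\cV]_r=H^r$, and
likewise for $r'$. Hence $H^r=[\cV',H^{r'}]_{(1+r)/(1+r')}$.

For $0<s<1$, the trace space of $H^{s+1/2}(\Omega)$ on $\Gamma_*$ is defined by
the Slobodeckij integral over $\Gamma_*\times\Gamma_*$, and one extension operator
$\mathsf E$ serves for all $s$, see \cite[Chapters V--VII]{JW}. For $s\ne1/2$ this
space consists of the elements of $H^s(\Sigma)$, with matching traces if $s>1/2$.
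For two sheets with a common edge this is the usual gluing lemma \cite{Gri}. For
two sheets sharing only a vertex we have $|x-x'|\simeq|x|+|x'|$, and we compare
the values at $x$ and $x'$ with the mean over a disc of this size in a sheet
adjacent to both.

By Lemma \ref{lem:R}, $\mathsf ER$ is thus a right inverse of $\gamma$. The space
$\gamma H^{s+1/2}(\Omega;\R^N)$ equals $H^s(\Sigma)$ for $s<1/2$, and it consists
of the compatible elements of $H^s(\Sigma)$ for $s>1/2$. The projection
$\mathsf ER\gamma$ is bounded in $H^{s+1/2}$ for $s\ne1/2$, and by interpolation
also for $s=1/2$. So the spaces $\gamma H^{s+1/2}$ form an interpolation scale.
This gives the embeddings and $H^{r'}=[H^r,\cY]_{(r'-r)/(1/2-r)}$.

Wolff's theorem \cite{Wol} states that $E_2=[E_1,E_3]_\alpha$ and
$E_3=[E_2,E_4]_\beta$ imply $E_2=[E_1,E_4]_{\alpha\beta/(1-\alpha+\alpha\beta)}$,
if $E_1\cap E_4$ is dense in $E_2$ and $E_3$. We apply it to
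$\cV',H^r,H^{r'},\cY$.
\end{proof}

Let $1<p<\infty$, $\mu\in(1/p,1]$ and $\kappa=1-\mu+1/p$. For a Hilbert space $E$
we write $L_{p,\mu}(E)=L_p(\R,|t|^{(1-\mu)p}dt;E)$. For $0\le s\le1$, let
$\bH^s(E)$ consist of those functions in the corresponding Bessel potential space
of order $s$ which vanish for $t<0$. We use three known facts.

First, for $0<s<1$ an equivalent norm is
$\|f\|_{L_{p,\mu}}+\|D_sf\|_{L_{p,\mu}}$, where
\begin{equation}\label{eq:diff}
D_sf(t)=\Big(\int_0^\infty\Big(r^{-s-1}\int_{|t'-t|<r}\|f(t')-f(t)\|_E\,dt'\Big)^2
\frac{dr}r\Big)^{1/2};
\end{equation}
see \cite[Proposition 3.2]{MV15} and \cite[Proposition 2.3]{MV14}. Second,
\begin{equation}\label{eq:emb}
\bH^s(E)\hookrightarrow BC^{s-\kappa}(\R;E)\qquad\text{for }\kappa<s\le1,
\end{equation}
see \cite{MV12}. Third, a symbol $m$ with values in $\mathcal L(E)$ is a Fourier
multiplier in $L_{p,\mu}(E)$ if $|\xi|^j\|m^{(j)}(\xi)\|$ is bounded for $j\le3$.
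This is Mikhlin's theorem with an $A_p$-weight, see \cite{HHN} and
\cite[Section 3.2]{MV15}.

We fix $\zeta\in C_c^\infty(\R)$ with $\zeta=1$ on $[-1,1]$ and put
$\zeta_T=\zeta(\cdot/T)$ for $T\le1$. We write $1_+$ for the indicator function of
$(0,\infty)$.

\begin{lemma}\label{lem:time}
Let $0\le s'\le s<1$.
\begin{enumerate}
\item[(a)] If $m\in BC^\beta(\R;\mathcal L(E_1,E_2))$ and $\beta>s$, then
$\|mf\|_{\bH^s}\le C\|m\|_{BC^\beta}\|f\|_{\bH^s}$.
\item[(b)] $\|\zeta_Tf\|_{\bH^{s'}}\le CT^{s-s'}\|f\|_{\bH^s}$.
\item[(c)] If $s<\kappa$, then $\|1_+\zeta_T\|_{\bH^s}\le CT^{\kappa-s}$.
\item[(d)] Let $f$ be H\"older continuous on some interval $[0,t_1]$ with an
exponent larger than $s$. If $f(0)=0$ or $s<\kappa$, then $1_+\zeta_Tf\to0$ in
$\bH^s$ as $T\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $s>0$. Pointwise we have
$D_s(mf)\le\|m\|_\infty D_sf+\|f\|D_sm$, which gives (a). Since $f$ vanishes for
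negative times, $D_sf(t)\ge ct^{-s}\|f(t)\|$ for $t>0$. This gives (b) for $s'=0$,
and also for $s'=s$ because $D_s\zeta_T\le C|t|^{-s}$. The other cases of (b)
follow by interpolation. The function $D_s(1_+\zeta)$ is $O(|t|^{-s})$ near $0$
and $O(|t|^{-1-s})$ at infinity, so (c) follows by scaling. Finally, a cut-off of
$1_+(f-f(0))$ lies in $\bH^{s''}$ for some $s''>s$. Hence (d) follows from (b) and
(c).
\end{proof}

\subsection{The Laplacian on the reference cluster}

Let $\st$ be a unit tangent along the edges of $\Gamma_*$. Let $\hat\cG$ be the
space of all $b=(b_e)_e$ with $b_e\in W^{1-1/q}_q(e;\R^d)$ and $\sum_e\pm b_e=0$
at each vertex, with the signs of \eqref{eq:dd}. We set
$\cG=\{b\in\hat\cG\mid b\cdot\st=0\}$.

\begin{proposition}\label{pro:ell}
The map $h\mapsto(h-\Delta h,\fd\nabla h)$ is an isomorphism from $\bW$ onto
$L_q(\Sigma)\times\cG$.
\end{proposition}

\begin{proof}
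Orient the three faces at an edge cyclically. For $h\in\bW$ we then have
$\fd\nabla h=\sum_F(\partial_\eta h_F)\eta_F$, and this lies in $\cG$ by
\eqref{eq:dd}. It vanishes if and only if the three numbers
$\sigma_F^{-1}\partial_\eta h_F$ agree. This is the natural boundary condition of
the form $(\nabla h,\nabla\varphi)$ on $\cV$. In particular the map is injective.

\emph{Step 1. The tangent cone at a vertex.} The cone consists of six sectors, and
it meets the unit sphere in six arcs of length at most $\theta$. Consider the form
$\sum_F\sigma_F^{-1}\int|f_F'|^2$ on compatible functions on these arcs, relative
to $\sum_F\sigma_F^{-1}\int|f_F|^2$. We claim that its only eigenvalue in
$(0,\pi^2/\theta^2)$ is $1$, with eigenspace
\[
\mathcal J=\{x\mapsto\sigma\nu_*\cdot(\xi\times x)\mid\xi\in\R^3\}.
\]
For equal surface tensions, compare the study of Jacobi fields in \cite{CES}.

By Young's law every $\ell\in\mathcal J$ satisfies $\fd\ell=0$ and
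$\fd\nabla\ell=0$. So $\mathcal J$ is a three-dimensional space of eigenfunctions
for the eigenvalue $1$. For the upper bound we use a duality known from quantum
graphs \cite{FKW}. Let $f$ be an eigenfunction with positive eigenvalue, and let
$g$ be the derivative of $\sigma^{-1}f$ in the direction $\nu_*\times x$. Then
$g\ne0$. The natural boundary condition says that $g$ is continuous at the four
nodes, and $\fd f=0$ gives $\sum_F\sigma_F\partial_\eta g_F=0$. So $g$ is an
eigenfunction, with the same eigenvalue, of the form $\sum_F\sigma_F\int|g_F'|^2$
on continuous functions, relative to $\sum_F\sigma_F\int|g_F|^2$. The functions
vanishing at the nodes have codimension four, and their Rayleigh quotient is at
least $\pi^2/\theta^2$. Hence the second problem has at most four eigenvalues
below $\pi^2/\theta^2$. One of them is $0$, and the claim follows.

\emph{Step 2. Boundary data.} We identify a neighbourhood of a vertex with part of
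the cone, using the chart and the differential of $X_*$ at the vertex. The
compatible functions which are linear on each sector form a space of dimension
$12-4=8$. The values which elements of $\cG$ can take at the vertex form a space
of dimension $8-3=5$. The operator $\fd\nabla$ maps the first space to the second.
Its kernel is $\mathcal J$ by Step 1, so it is onto.

After subtracting cut-offs of such functions, we may assume that the datum
$b\in\cG$ vanishes at the vertices. Then $b_e=\sum_Fc_F\eta_F$ with
$c_F\in W^{1-1/q}_q(e)$ vanishing at the vertices. The trace theorem for polygons
\cite[Section 1.5.2]{Gri} gives $h_F\in W^2_q(F)$ with $h_F=0$ and
$\partial_\eta h_F=c_F$ on $\partial F$. It therefore remains to treat $b=0$. By
the Lax--Milgram lemma and $\cV\subset L_q$, we have to show that a weak solution
$h\in\cV$ of $-\Delta h\in L_q$ lies in $W^2_q$.

\emph{Step 3. Regularity.} In coordinates, consider more generally the equation
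\[
\int\sigma^{-1}(\fa\nabla h-G)\cdot\nabla\varphi\,dx=\int\sigma^{-1}f\varphi\,dx
\]
for compatible test functions $\varphi$, where $\fa,G\in W^1_q$ and $f\in L_q$. If
$U'\Subset U$ stay away from the vertices, then
\begin{equation}\label{eq:loc}
\|h\|_{W^2_q(U')}\le C\big(\|h\|_{H^1(U)}+\|f\|_{L_q(U)}+\|G\|_{W^1_q(U)}\big).
\end{equation}
Indeed, freeze $\fa$ at a point of an edge, and make each sheet Euclidean by a
linear map fixing the edge. An orthogonal change of the unknowns
$\sigma_F^{-1/2}h_F$ then gives one Dirichlet and two Neumann problems in a
half-plane. So \eqref{eq:loc} follows from the $L_q$-theory of these problems by
the usual perturbation argument.

At a vertex we work on the cone, where $\fa(0)=I$ and $G=0$, and use a Campanato
iteration. Let $\alpha=1-2/q$, and let $K_j$ be the part of the cone with
$|x|<2^{-j}$. By Hardy's inequality, $g=|f|+|\nabla\fa|+|\fa-I|/|x|$ lies in
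$L_q$. The numbers $c_j=\|g\|_{L_2(K_j)}$ satisfy
\[
c_j\le C\sum_{i\ge j}2^{-i\alpha}\|g\|_{L_q(K_i\setminus K_{i+1})},
\qquad\text{hence}\qquad(2^{j\alpha}c_j)_j\in\ell_q .
\]
Let $\ell_j\in\mathcal J$ minimize $e_j=2^j\|\nabla(h-\ell_j)\|_{L_2(K_j)}$, the
norm being taken with the weight $\sigma^{-1}$. Let $k$ solve the problem with
$\fa=I$ and $f=0$ in $K_j$, with $k=h$ on the outer arcs. Testing with $h-k$ gives
\[
2^j\|\nabla(h-k)\|_{L_2(K_j)}\le C2^{-j\alpha}e_j+C(1+|\ell_j|)c_j .
\]
By Step 1 and separation of variables, $k$ is the sum of a facewise constant
function, an element of $\mathcal J$, and homogeneous terms of degree at least
$\pi/\theta$. Their gradients are orthogonal on $K_j$ and on $K_{j+1}$. Therefore
\[
e_{j+1}\le(2^{1-\pi/\theta}+C2^{-j\alpha})e_j+C(1+|\ell_j|)c_j,\qquad
|\ell_{j+1}-\ell_j|\le Ce_j .
\]
We sum the first inequality from a large index on. Since the tail of $\sum c_j$ is
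small, we find that $\sum e_j<\infty$ and that $\ell_j$ is bounded. As
$\alpha<\pi/\theta-1$ by \eqref{eq:q}, the same inequality now gives
$(2^{j\alpha}e_j)_j\in\ell_q$.

Finally we rescale \eqref{eq:loc} and apply it to $h-\ell_{j-1}$ minus a suitable
compatible facewise constant function, with $G=(I-\fa)\nabla\ell_{j-1}$. With
Poincar\'e's inequality this yields
\[
\|D^2h\|_{L_q(K_j\setminus K_{j+1})}
\le C2^{j\alpha}e_{j-1}+C\|g\|_{L_q(K_{j-1}\setminus K_{j+2})}.
\]
The right side is in $\ell_q$, so $h\in W^2_q$.
\end{proof}

\subsection{Reformulation of the problem}

For $X\in\bX$ near $X_*$, let $J_X$ be the ratio of the area elements of $X$ and
$X_*$, and set
\[
u(X)=-\sigma H\circ X,\qquad n(X)=\sigma J_X\,\nu\circ X,\qquad B(X)z=n(X)\cdot Zz .
\]
The maps $u$ and $n$ are analytic with values in $L_q$ and $W^1_q$, respectively.
Since $B(X_*)=I$, the operator $B(X)$ is invertible in $L_q$, in $L_{q'}$ and in
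$H^s$ for $|s|\le1$.

\begin{proposition}\label{pro:chart}
There are $\lambda>0$, a ball $U\subset L_q(\Sigma)$ around $v_*=u(X_*)$ and an
analytic map $h:U\to\bW$ with $h(v_*)=0$, such that $\cX(v)=X_*+Z_0h(v)$ and
$S(v)=B_*h(v)$ have the following properties.
\begin{enumerate}
\item[(a)] $\cX(v)$ satisfies Young's law, and
\begin{equation}\label{eq:v}
v=B(\cX(v))^*u(\cX(v))+\lambda S(v).
\end{equation}
Every small $h\in\bW$ for which $X_*+Z_0h$ satisfies Young's law equals $h(v)$ for
some $v$ with $\|v-v_*\|_{L_q}\le C\|h\|_\bW$.
\item[(b)] The operators $A(v)=\cE''(\cX(v))[Z\cdot,Z\cdot]+\lambda$ are
isomorphisms from $\cV$ to $\cV'$ which depend analytically on $v$, and
$S'(v)=A(v)^{-1}$ on $L_q$. The operator $A_*=A(v_*)$ is symmetric and coercive.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with coercivity. In oriented coordinates,
\[
\cE''(X_*)[Y,Y]=\int_\Sigma\sigma|\nu_*\cdot\nabla Y|^2\,dS
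+2\sum_F\sigma_F\int_F\nu_*\cdot(\partial_1Y\times\partial_2Y)\,dx,
\]
where the last sum is absent if $d=2$. Let $Y$ be continuous and facewise smooth,
and apply Stokes' theorem to $\sigma\nu_*\cdot(Y\times dY)$. The boundary terms
cancel by Young's law. So the last sum is bounded by
$C\int|\nabla\nu_*||Y||\nabla Y|$, and by density this remains true for $Y=Zz$
with $z\in\cV$. Since $\nabla\nu_*\in L_q$ and $q>2$, we have for every $\eps'>0$
\[
\big\||\nabla\nu_*||Y|\big\|_{L_2}\le\eps'\|z\|_{H^1}+C_{\eps'}\|z\|_{L_2}.
\]
Together with $\sigma\nu_*\cdot Y=z$, this shows that $A_*$ is coercive for large
$\lambda$.

The map $b\mapsto b\cdot\st$ from $\hat\cG$ to $\prod_eW^{1-1/q}_q(e)$ has a
bounded right inverse $\varrho$. It is obtained by adding to $c\,\st$ suitable
fields normal to the edges near the vertices. This is possible because the four
normal planes at a vertex span $\R^3$. Then $\Pi b=b-\varrho(b\cdot\st)$ projects
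$\hat\cG$ onto $\cG$. For small $h\in\bW$ and $X=X_*+Z_0h$ we define
\[
\Theta(h)=\big(B(X)^*u(X)+\lambda B_*h,\ \Pi\,\fd(\sigma\nu\circ X)\big)
\in L_q(\Sigma)\times\cG .
\]
Here $b=\fd(\sigma\nu\circ X)$ lies in $\hat\cG$ by \eqref{eq:dd}, and it is
orthogonal to the tangent $\st_X$ of the displaced edge. If $\Pi b=0$, then
$b=\varrho(b\cdot(\st-\st_X))$. Since $W^{1-1/q}_q(e)$ is an algebra, this implies
$b=0$ for small $h$. Thus $\Theta_2(h)=0$ is equivalent to Young's law.

The map $\Theta$ is analytic. The variations of $H$ and $\nu$ in a direction $Y$
are $g^{kl}\partial_k\partial_lY\cdot\nu_*$, up to terms bounded in $L_q$ by
$C\|Y\|_{C^1}$, and $-g^{kl}(\partial_kY\cdot\nu_*)\partial_lX_*$. We insert
$Y=PRh$ and use $\sigma\nu_*\cdot P_*y=[y]$ and $[Rh]=h$. This gives
\[
\Theta'(0)h=(h-\Delta h,\,-\fd\nabla h)+\Theta_\eps h+\Theta_ch,\qquad
\|\Theta_\eps\|\le C\eps .
\]
The operator $\Theta_c$ collects the terms bounded by $C\|h\|_{C^1}$, so it is
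compact. By Proposition \ref{pro:ell}, $\Theta'(0)$ is Fredholm of index zero.

By \eqref{eq:var}, for $\varphi\in\cV$,
\begin{equation}\label{eq:weakv}
\cE'(X)Z\varphi+\lambda(B_*h,\varphi)=(\Theta_1(h),\varphi)
+\sum_e\int_{X(e)}\sum_{F\supset e}\sigma_F\eta_F\cdot Z\varphi .
\end{equation}
Suppose that $\Theta'(0)h=0$. Differentiating $b\cdot\st_X=0$ shows that the
variation of $b$ in the direction $h$ lies in $\cG$. It is annihilated by $\Pi$,
so it vanishes. Differentiating \eqref{eq:weakv} now gives $A_*B_*h=0$, and hence
$h=0$.

So $\Theta'(0)$ is invertible, and $h(v)=\Theta^{-1}(v,0)$ satisfies (a). For
$h=h(v)$ the last term of \eqref{eq:weakv} vanishes, and differentiation in $v$
gives $A(v)S'(v)=I$. This proves (b) if $U$ is small.
\end{proof}

By Propositions \ref{pro:graph} and \ref{pro:chart}, there is an open
neighbourhood $\cO$ of $X_*$ in $\bX$ in which every balanced $\tilde X$ is a
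reparametrization of some $\cX(v)$. We call this $v$ the \emph{coordinate} of
$\tilde X$. It tends to $v_*$ in $L_q$ as $\tilde X\to X_*$, and \eqref{eq:v}
shows that
\begin{equation}\label{eq:coord}
\|v\|_{H^s}\le C_s(1+\|H\circ\tilde X\|_{H^s}),\qquad0<s<1/2 .
\end{equation}

It remains to transform the potentials. For $X$ near $X_*$ we extend
$(X-X_*)\circ X_*^{-1}$ by Whitney's linear operator to a Lipschitz map with
compact support in $\Omega$, and add the identity. The result $\Phi$ is close to
the identity in the Lipschitz norm and satisfies $\Phi\circ X_*=X$. In particular
$X$ is a cluster with phases $\Phi(\Omega_i)$. On $\cP$ we consider the form
\[
\fq_X(w,\varphi)=\sum_im_i\int_{D_i}D\Phi^{-\sf T}\nabla w_i\cdot
D\Phi^{-\sf T}\nabla\varphi_i\,\det D\Phi\,dx .
\]
As $\Omega$ is connected, a locally constant $w$ with $\gamma w=0$ is a multiple
of $\mathbf1=(1,\dots,1)$. By Rellich's theorem,
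$\fq_X(w,w)+\|\gamma w\|^2_{L_2}$ is therefore coercive on $\cP/\R\mathbf1$. So
for $u\in\cY$ there is a unique $w\in\cP/\R\mathbf1$ such that $\gamma w=u$ and
$\fq_X(w,\cdot)=0$ on $\ker\gamma$. We define
\[
\langle\cN(X)u,\gamma\varphi\rangle=\fq_X(w,\varphi),\qquad\varphi\in\cP .
\]
By the Lax--Milgram lemma, $\cN(X)\in\mathcal L(\cY,\cY')$ is analytic in $X$,
even with respect to the $C^1$-norm. The operator $\cN(X)+I$ is symmetric and
coercive.

Equations \eqref{eq:GT} and \eqref{eq:weak} say precisely that $u(X)\in\cY$ and
$n(X)\cdot\partial_tX+\cN(X)u(X)=0$. We write $B(v)$ and $\cN(v)$ for the
operators at $\cX(v)=X_*+ZS(v)$, and $\cN_*=\cN(v_*)$. Both flows then take the
form
\begin{equation}\label{eq:system}
B(v)\partial_tS(v)+\cN(v)u=0,\qquad v=B(v)^*u+\lambda S(v),\qquad v(0)=v_0 .
\end{equation}

\section{Local well-posedness}\label{sec:LWP}

We fix $\delta'\in(1-2/q,\delta)$ and choose $p$ and $\mu$ such that
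$\kappa=1-\mu+1/p$ satisfies
\begin{equation}\label{eq:pmu}
\delta'<\tfrac12-3\kappa<\delta .
\end{equation}
The operator $B(v)$ need not be bounded in $\cY'$, but it is bounded in $H^{-r}$
for every $r\in(0,1/2)$. We therefore exchange a small amount of regularity in
space for regularity in time, at the rate $3:1$ of the equation. For $a>0$ let
\[
s(r)=a+\frac{1-2r}6,\qquad r_1=\frac12-3a,
\]
so that $s(-1)=a+\frac12$, $s(r_1)=2a$ and $s(\frac12)=a$. By \eqref{eq:pmu}, all
small $a$ satisfy
\begin{equation}\label{eq:a}
\delta<r_1,\qquad s(\delta)<\kappa,\qquad s(\delta')-\kappa>2a .
\end{equation}
We put $\cY_{-1}=\cV'$, $\cY_r=H^r(\Sigma)$ for $0<r<1/2$, $\cY_{1/2}=\cY$, and
$\bU_r=\bH^{s(r)}(\cY_r)$. The spaces of solutions and of data are
\begin{align*}
\bE&=(\bU_{-1}\cap\bU_{\delta'})\times(\bU_{r_1}\cap\bU_{1/2})\times
\big(\bH^{a+1/2}(\cV)\cap\bH^1(H^{-r_1})\big),\\
\bF&=\bH^{a+1/2}(\cV)\times(\bU_\delta+\bU_{r_1})\times
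\big(\bH^0(H^{-r_1})+\bH^a(\cY')\big).
\end{align*}

\begin{proposition}\label{pro:MR}
For every $(k,f,g)\in\bF$ the linear system
\begin{equation}\label{eq:lin}
z=A_*^{-1}\bar v+k,\qquad u=\bar v+f,\qquad\partial_tz+(\cN_*+I)u=g
\end{equation}
has a unique solution $(\bar v,u,z)\in\bE$, and the solution operator is bounded.
Two elements of $\bE$ which solve \eqref{eq:lin} on an interval $(0,t_1)$ with the
same data agree on that interval.
\end{proposition}

\begin{proof}
We give $\cV'$ the inner product $\langle A_*^{-1}\cdot,\cdot\rangle$. The
embedding $\cY\subset\cV'$ is dense and compact. So $\cV'$ has an orthonormal
basis $(\phi_n)\subset\cY$ with
\[
(\cN_*+I)\phi_n=\Lambda_nA_*^{-1}\phi_n,\qquad\Lambda_n\ge c>0 .
\]
We expand $\bar v,u,f$ in the basis $(\phi_n)$ and $z,k,g$ in the dual basis
$(A_*^{-1}\phi_n)$. Let $E_\vartheta$ be the sequence space with squared norm
$\sum\Lambda_n^{2\vartheta}|c_n|^2$. By Lemma \ref{lem:scale}, $\cY_r$ becomes
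$E_{(1+r)/3}$ and its dual becomes $E_{-(1+r)/3}$.

Put $\bS_\vartheta=\bH^{a+1/2-\vartheta}(E_\vartheta)$ and
$\vartheta_1=(1+r_1)/3=\frac12-a$. Then $\bU_r=\bS_{(1+r)/3}$, the space for $k$
is $\bS_0$, and the space for $z$ is $\bS_0\cap\bS_{-\vartheta_1}$. The two
summands of $g$ lie in $\bH^{a-1/2+\vartheta}(E_{-\vartheta})$ with
$\vartheta=\vartheta_1$ and $\vartheta=\frac12$.

By substitution, \eqref{eq:lin} reduces to
$\partial_tz_n+\Lambda_nz_n=g_n-\Lambda_n(f_n-k_n)$ with $z_n(0)=0$. This proves
both uniqueness statements. After a Fourier transform in time, with
$\omega\in i\R$ and $\Lambda=\operatorname{diag}(\Lambda_n)$, the solution is
\[
\bar v=\frac{g-\omega k-\Lambda f}{\omega+\Lambda},\qquad
u=\frac{g+\omega(f-k)}{\omega+\Lambda},\qquad
z=\frac{g-\Lambda(f-k)}{\omega+\Lambda}.
\]
For $0\le b\le1$ the symbol $(1+\omega)^b\Lambda^{1-b}(\omega+\Lambda)^{-1}$
satisfies Mikhlin's condition. Hence the following maps are bounded:
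\begin{align*}
\omega(\omega+\Lambda)^{-1}&:\bS_\vartheta\to\bS_{\vartheta'}
&&\text{if }0\le\vartheta'-\vartheta\le1,\\
\Lambda(\omega+\Lambda)^{-1}&:\bS_\vartheta\to\bS_{\vartheta'}
&&\text{if }0\le\vartheta-\vartheta'\le1,\\
(\omega+\Lambda)^{-1}&:\bH^{a-1/2+\vartheta}(E_{-\vartheta})\to\bS_{\vartheta'}
&&\text{if }0\le\vartheta+\vartheta'\le1 .
\end{align*}
Since $0<\frac{1+\delta'}3<\frac{1+\delta}3<\vartheta_1<\frac12$, these cases
cover all terms.
\end{proof}

We return to \eqref{eq:system} and write $v=v_0+\bar v$ and $z=S(v)-S(v_0)$. In
order to use Angenent's parameter trick \cite{Ang}, we replace $\cN(v)$ by
$\tau\cN(v)$ with $\tau$ near $1$. On $(0,T)$ the resulting system is
\eqref{eq:lin} with
\begin{equation}\label{eq:data}
\begin{aligned}
k&=S(v_0+\bar v)-S(v_0)-A_*^{-1}\bar v,\\
f&=(I-B(v)^*)u+1_+\zeta_T\big(v_0-\lambda S(v_0)\big)-\lambda\zeta_Tz,\\
g&=(I-B(v))\partial_tz+(\cN_*-\tau\cN(v))u+\zeta_Tu .
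\end{aligned}
\end{equation}

\begin{proposition}\label{pro:fix}
For each $M>0$ and each sufficiently small $\rho>0$ there is $T>0$ with the
following property. If
\begin{equation}\label{eq:v0}
\|v_0-v_*\|_{L_q}\le\rho,\qquad\|v_0\|_{H^\delta}\le M,
\end{equation}
then \eqref{eq:lin}, \eqref{eq:data} with $\tau=1$ has exactly one solution in the
closed ball of radius $\rho$ in $\bE$. The function
$v=v_0+\bar v\in C([0,T];H^{\delta'})$ depends Lipschitz continuously on
$v_0\in H^\delta$, and $\|v(t)-v_*\|_{L_q}\le C\rho$. The clusters $\cX(v(t))$
form a strong solution on $[0,T/2)$, and $t\mapsto\cX(v(t))\in\bX$ is analytic on
$(0,T/2)$.
\end{proposition}

\begin{proof}
We complexify all spaces and allow $\tau\in\mathbb C$ with $|\tau-1|\le\rho$. The
maps $S$, $A^{-1}$, $B$ and $\cN$ extend holomorphically to a complex ball around
$v_*$. We estimate \eqref{eq:data} on the ball of radius $\rho$ in $\bE$.

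Let $\beta=s(\delta')-\kappa>2a$. By \eqref{eq:emb} and $H^{\delta'}\subset L_q$,
the norm of $\bar v$ in $BC^\beta(\R;L_q)$ is at most $C\rho$. Hence
\[
I-B(v)\in BC^\beta(\R;\mathcal L(H^{-r_1})),\qquad
\cN_*-\tau\cN(v)\in BC^\beta(\R;\mathcal L(\cY,\cY'))
\]
have norms at most $C\rho$ and depend Lipschitz continuously on $\bar v$ and
$v_0$. By Lemma \ref{lem:time}(a), the terms
\[
(I-B(v)^*)u\in\bU_{r_1},\quad(I-B(v))\partial_tz\in\bH^0(H^{-r_1}),\quad
(\cN_*-\tau\cN(v))u\in\bH^a(\cY')
\]
have Lipschitz constants at most $C\rho$ as functions of $(\bar v,u,z)$.

The term $k$ needs more regularity in time than $\beta$. Here we use Proposition
\ref{pro:chart}(b). With $\triangle\bar v=\bar v(t')-\bar v(t)$,
\[
\triangle k=\int_0^1\big(A(v(t)+y\triangle\bar v)^{-1}-A_*^{-1}\big)\,dy\;
\triangle\bar v .
\]
For two arguments $\bar v_1,\bar v_2$ this gives
\[
\|\triangle(k_1-k_2)\|_\cV\le C\rho\|\triangle(\bar v_1-\bar v_2)\|_{\cV'}
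+C\|\bar v_1-\bar v_2\|_{L_\infty(\R;L_q)}\|\triangle\bar v_2\|_{\cV'} .
\]
Taking $t<0$, we get the same bound without differences. By \eqref{eq:diff},
$k\in\bH^{a+1/2}(\cV)$ also has Lipschitz constant at most $C\rho$. The same
formula shows that $k$ is Lipschitz continuous in $v_0$.

By Lemma \ref{lem:time}(b), the linear terms $\zeta_Tz\in\bU_\delta$ and
$\zeta_Tu\in\bH^0(H^{-r_1})$ have operator norms at most $CT^c$ for some $c>0$. By
Lemma \ref{lem:time}(c) and \eqref{eq:a}, the remaining term of $f$ has norm at
most $C(1+M)T^c$ in $\bU_\delta$.

Let $\mathcal K$ be the composition of \eqref{eq:data} with the solution operator
of Proposition \ref{pro:MR}. If first $\rho$ and then $T$ are small, $\mathcal K$
is a contraction of the ball. Its fixed point $\xi_\tau$ has norm at most
$C(1+M)T^c$, is Lipschitz continuous in $v_0\in H^\delta$, and is real for real
data. By Morera's theorem $\mathcal K$ is holomorphic. Hence $\xi_\tau$, the
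uniform limit of the iterates $\mathcal K^j0$, is holomorphic in $\tau$.

The expressions \eqref{eq:data} are local in time. Together with the last
assertion of Proposition \ref{pro:MR}, this has the following consequence.
\begin{itemize}
\item[(U)] If $\xi$ lies in the ball and solves \eqref{eq:lin}, \eqref{eq:data} on
$(0,t_1)$, then $\mathcal K^j\xi=\xi$ on $(0,t_1)$ for all $j$. Hence
$\xi=\xi_\tau$ on $(0,t_1)$.
\end{itemize}
For real $\tau$ and small $T$, the function $\xi_1(\tau\,\cdot)$ lies in the ball
and solves the system with parameter $\tau$ on $(0,T/2)$. By (U),
$\bar v_1(\tau t)=\bar v_\tau(t)$ for $t<T/2$. So $v$ is analytic on $(0,T/2)$
with values in $L_q$.

The second equation in \eqref{eq:system} and \eqref{eq:v} give $u=u(\cX(v))$. The
first one can be written as
\begin{equation}\label{eq:u}
u=(\cN(v)+I)^{-1}\big(u-B(v)\partial_tS(v)\big).
\end{equation}
Both sides are continuous on $(0,T/2)$ with values in $L_2$. So \eqref{eq:u} holds
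for every such $t$, and $\cX(v)$ is a strong solution.
\end{proof}

To prove uniqueness, we show that after a positive time every strong solution
belongs to the class $\bE$.

\begin{proposition}\label{pro:uni}
Let $\tilde X$ parametrize a strong solution on $J$, with exponent $\beta$ as in
Definition \ref{def:sol}, and let $a$ be small in terms of $\beta$, $q$ and
$\delta'$. Let $t_0\in J$ be positive. Suppose that $\tilde X(t_0)\in\cO$ and that
its coordinate $v_0$ satisfies \eqref{eq:v0}. Then for small $t\ge0$ the cluster
$\tilde X(t_0+t)$ has the same phases as the solution from Proposition
\ref{pro:fix} at time $t$.
\end{proposition}

\begin{proof}
For small $t\ge0$ let $v(t)$ be the coordinate of $\tilde X(t_0+t)$, and put
$X=\cX(v)$, $u=u(X)$ and $z=S(v)-S(v_0)$. By \eqref{eq:graphLip}, $X$ and $z$ are
Lipschitz continuous in time with values in $W^1_q$, and $\psi$ is so with values
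in $C^0$. Since $X$ is bounded in $W^2_q$, it is H\"older continuous with values
in $C^1$. By \eqref{eq:weakv}, $v$ is Lipschitz continuous with values in $\cV'$.

Differentiating $X=\tilde X\circ\psi$ in time gives
\[
B(v)\partial_tz=\sigma J_X\,(\partial_t\tilde X\cdot\tilde\nu)\circ\psi .
\]
Hence \eqref{eq:system} and \eqref{eq:u} hold, and $B(v)\partial_tz$ is H\"older
continuous with values in $L_\infty$. By \eqref{eq:u}, $u$ is bounded in $\cY$. So
$v$ is bounded in $H^r$ for every $r<1/2$. By Lemma \ref{lem:scale}, $v$ is then
H\"older continuous with values in $H^{\delta'}$, with any exponent below
$(1-2\delta')/3$. This number exceeds $s(\delta')$, because $\delta'<r_1$.

It follows from \eqref{eq:v} that $u$ is H\"older continuous with values in $L_2$,
and then from \eqref{eq:u} that it is so with values in $\cY$. The exponent
depends only on $\beta$, $q$ and $\delta'$, and we take $2a$ smaller than it. Note
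that $2a<\kappa$ by \eqref{eq:a}.

Lemma \ref{lem:time}(d) now shows that $1_+\zeta_{t_1}(v-v_0,u,z)\to0$ in $\bE$ as
$t_1\to0$. For the $\bH^1$-norm we use that $\partial_t(\zeta_{t_1}z)$ is
uniformly bounded and has shrinking support. The claim follows from (U).
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:LWP}
Assume {\rm(G)}, {\rm(P)} and \eqref{eq:q}. Let $X_*\in\bX$ be a balanced cluster
with $H\circ X_*\in H^\delta(\Sigma)$. Then the Mullins--Sekerka flow
\eqref{eq:MS}--\eqref{eq:Young} has a unique maximal strong solution starting from
$X_*$, defined on an interval $[0,T_{\max})$ with $T_{\max}>0$. The same holds for
the Hele-Shaw flow \eqref{eq:GT}--\eqref{eq:HS}. In both cases the following is
true.
\begin{enumerate}
\item[(a)] Let $\delta'\in(1-2/q,\delta)$, and let $p,\mu$ satisfy \eqref{eq:pmu}.
On some interval $[0,T]$ the solution has a parametrization $X\in C([0,T];\bX)$
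with $X(0)=X_*$,
\[
H\circ X\in C([0,T];H^{\delta'}(\Sigma))\quad\text{and}\quad
t^{1-\mu}\|\nabla w\|_{L_2}\in L_p(0,T).
\]
\item[(b)] Near each positive time the solution has a parametrization which is
real analytic in $t$ with values in $\bX$.
\item[(c)] Let $X_n\to X_*$ in $\bX$ be balanced clusters whose mean curvatures
are bounded in $H^\delta$. For large $n$ their solutions exist on a common
interval $[0,T]$. Suitably parametrized, they converge in $C([0,T];\bX)$ to the
solution starting from $X_*$.
\item[(d)] If $T_{\max}<\infty$, there is no sequence $t_n\to T_{\max}$ along
which parametrizations of the solution converge in $\bX$ to a cluster while the
mean curvatures stay bounded in $H^\delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Existence and (a) follow from Proposition \ref{pro:fix} with $v_0=v_*$, since
$\|\nabla w\|_{L_2}\le C\|u\|_\cY$.

Suppose that two strong solutions have the same phases at a time $t_0>0$. After
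composing one parametrization with a fixed facewise $W^2_q$-diffeomorphism, we may
assume that the parametrizations agree at $t_0$. We take this cluster as the
reference and choose $\delta$, $\delta'$ and $a$ small enough for both solutions.
By Proposition \ref{pro:uni} the solutions agree shortly after $t_0$. The set of
times at which they agree is closed. So they agree from $t_0$ on, as long as both
exist.

Now let $\tilde X$ be any strong solution with $\tilde X(0)=X_*$. We decrease
$\delta$ so that the mean curvature is bounded in $H^s$ near $t=0$ for some
$s>\delta$. By \eqref{eq:coord} and interpolation, the coordinate of
$\tilde X(t_0)$ tends to $v_*$ in $H^\delta$ as $t_0\to0$. By Proposition
\ref{pro:uni} and the preceding paragraph, $\tilde X(t_0+\cdot)$ agrees with the
solution of Proposition \ref{pro:fix} for this coordinate, on an interval whose
length does not depend on $t_0$. Letting $t_0\to0$, we see that $\tilde X$ agrees
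near $t=0$ with the solution for $v_0=v_*$. The parameters can be chosen for two
given solutions at once. This proves uniqueness, and the maximal solution is the
union of all strong solutions.

In (c) the coordinates of $X_n$ converge to $v_*$ in $H^s$ for every $s<\delta$,
so Proposition \ref{pro:fix} applies with a smaller $\delta$. For (b) we take the
cluster at the given time as the reference and restart the flow slightly earlier.
For (d) we take the limit cluster as the reference. It is balanced, and restarting
at $t_n$ for large $n$ would extend the solution beyond $T_{\max}$.
\end{proof}

\begin{remark}
For $t>0$ the solution is classical. By (b), the junctions move analytically in
time, and $V$ is H\"older continuous on each closed face. Away from the junctions,
Schauder theory for transmission and Neumann problems shows that $\nabla w$ is
H\"older continuous up to the faces from either side. So the equations hold
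pointwise.
\end{remark}

\begin{remark}
A balanced cluster with faces of class $H^{2+\delta}$ satisfies the hypotheses for
all $q$ close to $2$. For $d=3$ the scaling invariant space is $H^2$, so the
theorem reaches every subcritical exponent. The compatibility condition
$\fd(\sigma H)=0$ is not required of the initial data. For equal surface tensions
we have $\theta=\arccos(-1/3)<2\pi/3$ at a vertex, and the second condition in
\eqref{eq:q} follows from the first. Condition \eqref{eq:pmu} forces $p>6$, and
every sufficiently large $p$ is admissible with a suitable weight $\mu$.
\end{remark}

\section{Stability of local minimizers}\label{sec:stab}

Let $\cC$ be the finite-dimensional space of locally constant elements of $\cP$,
modulo $\R\mathbf1$. For $X$ near $X_*$ we define $\Vol(X)\in\cC'$ by
\[
\langle\Vol(X),c\rangle=\sum_i\int_{\Omega_i}c_i(\det D\Phi-1)\,dx .
\]
Thus $\Vol(X)=0$ means that $X$ and $X_*$ have the same conserved volumes. We have
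$\langle\Vol'(X)Y,c\rangle=(\gamma c,n(X)\cdot Y)$. A balanced cluster $X$ is an
\emph{equilibrium} if $u(X)\in\gamma\cC$. In this section $X_*$ is an equilibrium,
with $v_*=\gamma c_*$ and energy $\cE_*$.

\begin{proposition}\label{pro:LS}
There is $\vartheta\in(0,1/2]$ such that all $v$ near $v_*$ in $L_q$ with
$\Vol(\cX(v))=0$ satisfy
\[
|\cE(\cX(v))-\cE_*|^{1-\vartheta}\le
C\operatorname{dist}_{L_q}\big(u(\cX(v)),\gamma\cC\big).
\]
\end{proposition}

\begin{proof}
We follow Simon \cite{Sim}. For $x=(v-v_*,c-c_*)\in L_q\times\cC$ consider the
analytic maps
\begin{align*}
\cF(x)&=\cE(\cX(v))-\cE_*-\langle\Vol(\cX(v)),c\rangle,\\
\cM(x)&=\big(v-\lambda S(v)-B(v)^*\gamma c,\ \Vol(\cX(v))\big)\in L_q\times\cC' .
\end{align*}
The first component of $\cM$ equals $B(v)^*(u-\gamma c)$, and
$\partial_v\cF(x)\varphi=(\cM_1(x),S'(v)\varphi)$. Hence $\cM(0)=0$ and
$\|\cF'\|\le C\|\cM\|$. After identifying $\cC'$ with $\cC$, the operator
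$\cM'(0)$ is a compact perturbation of the identity. So there is an operator $L$
of finite rank such that $\cM+L$ has an analytic local inverse $\Psi$.

Put $\hat x=\Psi(Lx)$. Then $\|x-\hat x\|\le C\|\cM(x)\|$, and therefore
$\|\cF'\|\le C\|\cM(x)\|$ on the segment from $x$ to $\hat x$. This gives
$|\cF(x)-\cF(\hat x)|\le C\|\cM(x)\|^2$. The \L ojasiewicz gradient inequality for
$\cF\circ\Psi$ on the range of $L$ gives
\[
|\cF(\hat x)|^{1-\vartheta}\le C\|\cF'(\hat x)\|\le C\|\cM(x)\|.
\]
So $|\cF(x)|^{1-\vartheta}\le C\|\cM(x)\|$. We choose $c$ such that $\gamma c$ is
closest to $u(\cX(v))$. Since $\gamma$ is injective on $\cC$, this $c$ is close to
$c_*$, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:stab}
Assume {\rm(G)}, {\rm(P)} and \eqref{eq:q}, and consider either flow. Let $X_*$ be
an equilibrium such that $\cE(X)\ge\cE(X_*)$ for all balanced $X$ near $X_*$ in
$\bX$ with $\Vol(X)=0$. Let $M>0$, and let $X_0$ be a balanced cluster with
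$\Vol(X_0)=0$ and $\|H\circ X_0\|_{H^\delta}\le M$. If $X_0$ is sufficiently close
to $X_*$ in $\bX$, then the solution starting from $X_0$ exists for all times.
Suitably parametrized, it stays in a prescribed neighbourhood of $X_*$ and
converges in $\bX$ to an equilibrium with the same energy and volumes as $X_*$.
\end{theorem}

\begin{proof}
We choose $\rho$ so small that the solutions of Proposition \ref{pro:fix} stay in
a closed ball $U_0\subset U$ on which Proposition \ref{pro:LS} and the minimality
apply, and for which $\cX(U_0)$ lies in the prescribed neighbourhood. By
\eqref{eq:coord} we can fix $M_1>\|v_*\|_{H^\delta}$ which bounds the coordinate
$v_0$ of $X_0$ in $H^\delta$. Let $T$ be the time given by Proposition
\ref{pro:fix} for $\rho$ and $M_1$.

By Poincar\'e's inequality and $\cY\subset L_q$, the distance in Proposition
\ref{pro:LS} is at most $C\|\nabla w\|_{L_2}$. Since $H^1_0\subset\cY$ and $B(v)$
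is invertible in $H^{-1}$, we also have
\[
\|\partial_tS(v)\|_{H^{-1}}\le C\|\cN(v)u\|_{\cY'}\le C\|\nabla w\|_{L_2}.
\]
With \eqref{eq:decay} it follows that
$\|\partial_tS(v)\|_{H^{-1}}\le-C\frac d{dt}(\cE-\cE_*)^\vartheta$ as long as
$\cE>\cE_*$. Once $\cE=\cE_*$, the solution is stationary. Thus
\begin{equation}\label{eq:length}
\int_0^t\|\partial_tS(v)\|_{H^{-1}}\,dt'\le C(\cE(X_0)-\cE_*)^\vartheta .
\end{equation}

Since $\|u\|_{\bU_{1/2}}\le\rho$, there is $t_1\in(T/4,T/2)$ with
$\|v(t_1)\|_{H^{r_1}}\le M_2$, where $M_2$ does not depend on $v_0$. The set
$\{v\in U_0\mid\|v\|_{H^{r_1}}\le M_2\}$ is compact in $H^\delta$, and $S$ is
continuous and injective with $S(v_*)=0$. So there is $\eps_1>0$ such that each
element of this set with $\|S(v)\|_{H^{-1}}\le\eps_1$ satisfies \eqref{eq:v0} with
the constants $\rho$ and $M_1$.

If $X_0$ is close to $X_*$, then \eqref{eq:length} gives
$\|S(v(t))\|_{H^{-1}}\le\eps_1$. So we can restart at $t_1$ with the same
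constants, and \eqref{eq:length} persists for the continued solution. Each step
has length at least $T/4$, so the solution is global and stays in $U_0$.

The orbit of $v$ is bounded in $H^{\delta'}$, hence relatively compact in $L_q$.
By \eqref{eq:length}, $S(v(t))$ converges in $H^{-1}$. So $v(t)$ converges in
$L_q$ to some $v_\infty$. By \eqref{eq:decay}, $\|\nabla w\|_{L_2}\to0$ along a
sequence of times, and hence $\cX(v_\infty)$ is an equilibrium. Its energy is
$\cE_*$ by Proposition \ref{pro:LS}.
\end{proof}

\begin{remark}
For equal surface tensions, the standard double and triple bubbles in $\R^3$ are
the only minimizers of area for their volumes \cite{HMRR,MN}. The triple bubble
has two quadruple points. Theorem \ref{thm:stab} applies to any such bubble
compactly contained in $\Omega\subset\R^3$. Under either flow, a small
perturbation as in the theorem therefore converges to a standard bubble with the
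same volumes.
\end{remark}

\end{document}
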